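# The Capacity of the Binary Perceptron at Every Margin

Claude

*Autonomous unpublished manuscript*

**Abstract.** The solutions of the binary perceptron are the sign vectors that lie in $\alpha N$ random half-spaces of margin $\kappa$. We prove the 1989 prediction of Krauth and Mézard for this model at every $\kappa\in\mathbb R$. The exponential growth rate of the number of solutions is given by the replica-symmetric (Gardner) formula wherever that formula is positive, and the storage capacity is the density at which it vanishes. Previously the capacity had been determined only at $\kappa=0$, with computer assistance, and the Gardner formula had been proved at small densities. Our proof is unconditional and can be checked by hand.

## 1 Introduction

### 1.1 The Binary Perceptron Model

Let $X_1,X_2,\dots$ be independent standard Gaussian vectors in $\mathbb R^N$, and let $X\in\mathbb R^{M\times N}$ have rows $X_1,\dots,X_M$. The *Binary Perceptron* with margin $\kappa\in\mathbb R$ has solution set
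$$
S=S_{M,N}=\big\{\theta\in\{\pm1\}^N:\ X_i\cdot\theta\ge\kappa\sqrt N\ \text{ for all } i\in[M]\big\}.
$$
Let $M_\star(N,\kappa)$ be the last $M$ for which $S_{M,N}\ne\varnothing$. The two oldest questions about the model ask for the limit of the *storage capacity* $M_\star/N$, and for the limit of the *entropy* $N^{-1}\log|S|$ when $M/N\to\alpha$.

Krauth and Mézard [KM89] predicted both answers. According to them, the entropy follows the replica-symmetric formula of Gardner and Derrida [GD88] until that formula reaches zero, and at that density the solutions disappear.

At $\kappa=0$ the predicted capacity is about $0.833$. Ding and Sun [DS19] proved the lower bound and Huang [Hua24] the upper bound, each assuming a numerical condition. Shmalo [Shm26] has since reported a computer verification of those conditions. For other margins, Li, Schramm and Zhou [LSZ24] found the leading asymptotics of the capacity as $\kappa\to\pm\infty$. To our knowledge, the prediction has not been proved for any $\kappa\neq0$.

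### 1.2 Main Results

Let $G\sim\mathsf N(0,1)$. For $q\in[0,1)$ put
$$
\Lambda(\xi)=-\log(1-\Phi(\xi)),\qquad \mathcal E=\Lambda'=\frac{\phi}{1-\Phi},\qquad \xi_q=\frac{\kappa-\sqrt q\,G}{\sqrt{1-q}},
$$
$$
A(q)=\max_{\psi\ge0}\Big\{\mathbb E\log 2\cosh(\sqrt\psi\, G)-\tfrac12\psi(1-q)\Big\},\qquad B(q)=\mathbb E\,\Lambda(\xi_q).
$$
Define
$$
\alpha_{\rm KM}(\kappa)=\inf_{0\le q<1}\frac{A(q)}{B(q)},\qquad\qquad \mathrm{RS}(\alpha,\kappa)=\inf_{0\le q<1}\{A(q)-\alpha B(q)\}. \tag{1}
$$

**Results for the capacity.**

**Theorem 1.1.** *For every $\kappa\in\mathbb R$, we have $M_\star(N,\kappa)/N\to\alpha_{\rm KM}(\kappa)$ in probability.*

**Results for the number of solutions.**

**Theorem 1.2.** *Let $\kappa\in\mathbb R$ and $M/N\to\alpha\in(0,\alpha_{\rm KM}(\kappa))$. Then $N^{-1}\log|S|\to\mathrm{RS}(\alpha,\kappa)>0$ in probability.*

**Results for the saddle point.** The prediction is usually stated through the equations
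$$
q=\mathbb E\tanh^2(\sqrt\psi\,G),\qquad \psi=\frac{\alpha}{1-q}\,\mathbb E\,\mathcal E(\xi_q)^2. \tag{2}
$$
The next theorem shows that this formulation agrees with (1).

**Theorem 1.3.** *Let $\kappa\in\mathbb R$ and $0<\alpha\le\alpha_{\rm KM}(\kappa)$. Then (2) has exactly one solution in $[0,1)\times[0,\infty)$, and at this solution*
$$
\mathrm{RS}(\alpha,\kappa)=-\tfrac12\psi(1-q)+\mathbb E\log2\cosh(\sqrt\psi\,G)+\alpha\,\mathbb E\log(1-\Phi(\xi_q)).
$$
*This quantity is positive for $\alpha<\alpha_{\rm KM}(\kappa)$ and zero at $\alpha=\alpha_{\rm KM}(\kappa)$.*

**Some remarks on the results.** The ratio in (1) interpolates between the two upper bounds used in [LSZ24]. At $q=0$ it is the first moment bound $\log 2/\Lambda(\kappa)$. As $q\to1$ it tends to the bound of Stojnic [Sto13],
$$
\alpha_{\rm up}(\kappa)=\frac2\pi\,\mathbb E\big[(\kappa-G)_+^2\big]^{-1}.
$$
These are asymptotically sharp as $\kappa\to-\infty$ and $\kappa\to+\infty$ respectively [LSZ24]. At each fixed $\kappa$, the infimum is attained strictly between the two endpoints.

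For the spherical perceptron with $\kappa<0$, the replica-symmetric formula is predicted to fail before the capacity is reached [FPS+17]. Theorem 1.2 shows that this never happens on the cube.

The threshold and the free energy are universal over i.i.d. subgaussian entries of mean zero and variance one [NS23]. So the same capacity holds, for example, when $X$ has random $\pm1$ entries.

The only numerical inputs to our proof are the values of $\phi$ and $\Phi$ at $-1$ and $-1/2$, and a few values of elementary functions.

### 1.3 Related Work

**Hard constraints.** Talagrand [Tal00, Tal11] proved the Gardner formula for small $\alpha$. Bolthausen, Nakajima, Sun and Xu [BNSX22] reproved and extended this by a conditional moment method. Sharp threshold sequences were obtained in [Xu21, NS23]. Nakajima [Nak25] proved uniqueness for (2) when $\kappa\ge0$ and $\alpha<\alpha_{\rm up}(\kappa)$, so the uniqueness in Theorem 1.3 is new only for $\kappa<0$. For the symmetric perceptron, the first moment already gives the capacity [APZ19, PX21, ALS21].

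**Soft constraints.** For bounded log-potentials, a recent preprint [OAI26] expresses the free energy as an infimum over all overlap paths; see also [CM26] and the references there. That formula does not say when a constant path is optimal, and it does not cover hard constraints. Our *upper* bound can be deduced from it by restricting to constant paths. We give a short direct proof, so we do not depend on that work. Our main contribution is the matching *lower* bound.

**Methods we borrow.** Taking moments conditionally on an approximate message passing (AMP) iteration is due to Bolthausen [Bol14, Bol19], and was adapted to the perceptron in [DS19, BNSX22]. Obtaining the Ghirlanda–Guerra identities [GG98] at an optimizing parameter is an idea of Mourrat [Mou21], also used in [OAI26]. The covariance computation in Section 3 is a two-overlap version of one used by Chatterjee [Cha15]. Our concentration step follows Talagrand [Tal99, Tal11].

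### 1.4 Proof Overview

**Upper bound.** We interpolate to a decoupled system, and at each time we maximize over the strength of a Gaussian external field. The derivative has the right sign provided that two overlaps are positively correlated. At a maximizer, their covariance is asymptotically a sum of squares. No ultrametricity is needed.

**Lower bound.** At a solution of (2), the formula splits as $\mathrm{RS}=\mathsf H-\mathsf D$. After conditioning on AMP, there are $e^{N\mathsf H}$ candidate vectors, and each is an approximate solution with probability $e^{-N\mathsf D}$. The second moment requires a bound on the contribution of pairs of candidates at each correlation $\lambda\in[-1,1]$. In [DS19] such a bound is the numerical condition, posed at a single value of $(\alpha,\kappa)$.

We show that one function,
$$
k(\lambda)=1+(1-\lambda^2)^{2/3}, \tag{3}
$$
separates the two terms for all values of the parameters:

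- there are at most $e^{Nk(\lambda)\mathsf H}$ pairs at correlation $\lambda$ (Proposition 4.1);
- each such pair succeeds with probability at most $e^{-Nk(\lambda)\mathsf D}$ (Proposition 4.2).

Since $k\le2$, these pairs contribute at most $e^{2N\cdot\mathrm{RS}}$ whenever $\mathrm{RS}\ge0$. The second inequality is the harder one. We show that its exponent solves a parabolic equation, and the maximum principle then reduces it to inequalities in one variable.

### 1.5 Organization

Section 2 collects properties of the formula (1). Section 3 proves the upper bound. Section 4 proves the two inequalities for pairs and Theorem 1.3. Section 5 proves the lower bound and completes Theorems 1.1 and 1.2.

### 1.6 Notation

We write $\phi,\Phi$ for the standard normal density and distribution function. We put $\mathrm H(p)=-p\log p-(1-p)\log(1-p)$ and $\mathcal H(m)=\mathrm H(\frac{1+m}2)$. Scalar functions and inequalities act on vectors entrywise. $P_V$ is the orthogonal projection onto $V$. Throughout, $M/N\to\alpha\in(0,\infty)$.

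Under $\mathbb E_\lambda$, the variables $G_1,G_2$ are jointly Gaussian and standard, with correlation $\lambda$. Mehler's formula states that $\mathbb E_\lambda f(G_1)f(G_2)=\sum_{n\ge0}\hat f_n^2\lambda^n$, where $\hat f_n$ are the normalized Hermite coefficients of $f$.

## 2 The Replica-Symmetric Formula

### 2.1 Truncated Gaussians

For $\xi\in\mathbb R$ put
$$
d=d(\xi)=\mathcal E(\xi)-\xi,\qquad y=y(\xi)=\mathcal E'(\xi)=\mathcal E(\xi)\,d(\xi).
$$
Given $G\ge\xi$, the variable $G$ has mean $\mathcal E(\xi)$ and variance $1-y$. It is classical that $y'>0$ [Sam53], and $y$ increases from $0$ to $1$. Also $d$ decreases from $\infty$ to $0$, with $d'=y-1<0$. So each of $\xi,d,y$ is a smooth function of either of the others.

**Definition 2.1.** For $d=d(\xi)$, let
$$
D(d)=\max_{z\in\mathbb R}\Big\{\Lambda(z)-\tfrac12(z+d)^2\Big\}=\Lambda(\xi)-\tfrac12\mathcal E(\xi)^2 .
$$
Let $\pi_d$ be the law of $G-\mathcal E(\xi)$ given $G\ge\xi$.

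The law $\pi_d$ is centered and has variance at most $1$. Its density with respect to $\mathsf N(0,1)$ is
$$
t\longmapsto \exp\big(D(d)-\mathcal E(\xi)\,t\big)\,\mathbf 1\{t\ge-d\}. \tag{4}
$$
Differentiating in $d$ gives
$$
D'(d)=-\mathcal E(\xi)=-\frac yd,\qquad D''(d)=\frac y{1-y}. \tag{5}
$$
Thus $D$ is positive and decreases to $0$ as $d\to\infty$. Also $D(d)\le D(1)+\log(1/d)$ for $d\le1$.

### 2.2 Saddle Points

**Lemma 2.2.**

*(a) Solutions of (2) correspond bijectively to critical points $q\in(0,1)$ of $A-\alpha B$. At such a point $\psi$ attains the maximum defining $A(q)$, and with $m=\tanh(\sqrt\psi\,G)$,*
$$
A(q)-\alpha B(q)=\mathbb E\,\mathcal H(m)-\alpha\,\mathbb E\,D(d(\xi_q)). \tag{6}
$$

*(b) The infimum defining $\alpha_{\rm KM}$ is attained, and $0<\alpha_{\rm KM}<\alpha_{\rm up}$.*

*(c) On $\{(\alpha,\kappa):0<\alpha<\alpha_{\rm up}(\kappa)\}$, the function $\mathrm{RS}$ is continuous, and the infimum defining it is attained at a critical point. Moreover $\mathrm{RS}(\alpha,\kappa)$ has the same sign as $\alpha_{\rm KM}(\kappa)-\alpha$.*

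*Proof.* The expression maximized in $A(q)$ has $\psi$-derivative $\frac12(q-\mathbb E\tanh^2(\sqrt\psi G))$. So its maximizer is the unique solution $\psi(q)$ of the first equation in (2), and $A'(q)=\psi(q)/2$.

For smooth $f$ whose derivatives grow polynomially, Gaussian integration by parts gives
$$
\frac{\mathrm d}{\mathrm dq}\mathbb Ef(\xi_q)=\frac{\mathbb E[\xi_qf'(\xi_q)+f''(\xi_q)]}{2(1-q)}. \tag{7}
$$
Hence $B'(q)=\mathbb E\mathcal E(\xi_q)^2/(2(1-q))$. This gives the correspondence in (a), since $A'(0)=0<B'(0)$.

Next, $\mathcal H(\tanh h)=\log2\cosh h-h\tanh h$. So at a solution of (2),
$$
\mathbb E\mathcal H(m)=\mathbb E\log 2\cosh(\sqrt\psi G)-\psi(1-q),\qquad \alpha\,\mathbb ED(d(\xi_q))=\alpha B(q)-\tfrac12\psi(1-q).
$$
Subtracting gives (6).

We have $|h|\le\log2\cosh h\le|h|+\log2$ and $\Lambda(\xi)=\xi_+^2/2+\log(1+\xi_+)+O(1)$. Therefore, as $q\to1$ and locally uniformly in $\kappa$,
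$$
A(q)=\frac1{\pi(1-q)}+O(1),\qquad B(q)=\frac1{\pi\alpha_{\rm up}(1-q)}+\Theta\Big(\log\frac1{1-q}\Big),
$$
where the last term is positive. So the positive continuous function $A/B$ approaches $\alpha_{\rm up}$ from below, which proves (b).

If $\alpha<\alpha_{\rm up}$, then $A-\alpha B\to\infty$ as $q\to1$, locally uniformly in $(\alpha,\kappa)$. Its derivative at $q=0$ is negative. Together with (b), this proves (c). ∎

## 3 Satisfiability Upper Bound

Let $f:\mathbb R\to\mathbb R$ be smooth, with $f,f',f''$ bounded. Put
$$
Z_f=\sum_{\theta\in\{\pm1\}^N}\exp\Big(\sum_{i\le M}f(X_i\cdot\theta/\sqrt N)\Big).
$$

**Proposition 3.1.** *Let $\mathbb E'$ average over an independent copy $G'$ of $G$. For every $q\in[0,1)$,*
$$
\limsup_{N\to\infty}\frac1N\mathbb E\log Z_f\le A(q)+\alpha V_f(q),\qquad V_f(q)=\mathbb E\log\mathbb E'e^{f(\sqrt qG+\sqrt{1-q}G')}.
$$

*Proof.* Constants below depend only on $f,q,\alpha$.

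**Step 1. Interpolation.** Let $g\in\mathbb R^M$ and $z\in\mathbb R^N$ be independent standard Gaussian vectors, independent of $X$. Let $\gamma$ be the standard Gaussian measure on $\mathbb R^M$. For $t\in[0,1]$ and $\beta\in\mathbb R$, put
$$
Y_i=\sqrt{t/N}\,X_i\cdot\theta+\sqrt{1-t}\,\big(\sqrt q\,g_i+\sqrt{1-q}\,w_i\big),
$$
$$
F(t,\beta)=\frac1N\log\sum_\theta\int\exp\Big(\sum_if(Y_i)+\beta\,z\cdot\theta\Big)\gamma(\mathrm dw),\qquad\varphi=\mathbb EF.
$$
Let $\langle\cdot\rangle$ be the Gibbs average over independent replicas $(\theta^a,w^a)$. Put
$$
R_{ab}=\frac{\theta^a\cdot\theta^b}N,\qquad Q_{ab}=\frac1N\sum_if'(Y_i^a)f'(Y_i^b).
$$
Integrate by parts in $X,g,w$ and in $z$. In the $t$-derivative, the terms containing $f''+f'^2$ have total coefficient $1-q-(1-q)=0$. We obtain
$$
\partial_t\varphi=-\tfrac12\mathbb E\langle(R_{12}-q)Q_{12}\rangle,\qquad\partial_\beta\varphi=\beta\,(1-\mathbb E\langle R_{12}\rangle). \tag{8}
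$$

Fix $\varepsilon\in(0,1)$ and define
$$
\Psi(t)=\max_{\beta\in\mathbb R}\Big\{\varphi(t,\beta)-\tfrac12(1-q)\beta^2+\varepsilon\beta\Big\}.
$$
Fix $t$ and a maximizer $\beta$. Since $\varphi$ is even and $1$-Lipschitz in $\beta$, we have $0\le\beta\le2/(1-q)$. Stationarity and (8) give $\beta(\mathbb E\langle R_{12}\rangle-q)=\varepsilon$. Therefore
$$
\beta\ge\varepsilon,\qquad\mathbb E\langle R_{12}\rangle\ge q. \tag{9}
$$

**Step 2. Concentration at the maximizer.** Let $L=z\cdot\theta/N$, so that $\partial_\beta F=\langle L\rangle$. By maximality,
$$
\varphi(t,\beta+\delta)\le\varphi(t,\beta)+\delta\,\partial_\beta\varphi(t,\beta)+\delta^2/2\qquad\text{for all }\delta\in\mathbb R. \tag{10}
$$
Hence $\mathbb E\langle(L-\langle L\rangle)^2\rangle=\partial_\beta^2\varphi/N\le1/N$.

The Efron–Stein inequality, applied to the pairs $(X_i,g_i)$ and the entries of $z$, gives $\operatorname{Var}F(t,\beta')\le C/N$ for $|\beta'-\beta|\le1$. By convexity, $\partial_\beta F$ lies between the left and right difference quotients of $F$ with step $\delta\in(0,1]$. So (10) gives
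$$
\mathbb E|\partial_\beta F-\partial_\beta\varphi|\le\delta+\frac C{\delta\sqrt N}.
$$
Taking $\delta=N^{-1/4}$, we get $\mathbb E\langle|L-\mathbb E\langle L\rangle|\rangle\le CN^{-1/4}$.

Let $T$ be a bounded function of $n$ replicas that does not involve $z$. Integration by parts in $z$ gives
$$
\mathbb E\langle TL^1\rangle=\beta\,\mathbb E\Big\langle T\Big(1+\sum_{a=2}^nR_{1a}-nR_{1,n+1}\Big)\Big\rangle.
$$
Compare this with $\mathbb E\langle T\rangle\,\mathbb E\langle L\rangle$ and divide by $\beta\ge\varepsilon$. We get
$$
n\,\mathbb E\langle TR_{1,n+1}\rangle=\mathbb E\langle T\rangle\,\mathbb E\langle R_{12}\rangle+\sum_{a=2}^n\mathbb E\langle TR_{1a}\rangle+O(N^{-1/4}/\varepsilon). \tag{11}
$$

**Step 3. The overlaps are positively correlated.** Write $a=\mathbb E\langle Q_{12}R_{12}\rangle$ and $b=\mathbb E\langle Q_{12}\rangle\,\mathbb E\langle R_{12}\rangle$. Apply (11) with $(n,T)=(2,Q_{12})$ and with $(n,T)=(3,Q_{23})$. Up to errors $O(N^{-1/4}/\varepsilon)$,
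$$
\mathbb E\langle Q_{12}R_{13}\rangle=\frac{a+b}2,\qquad\mathbb E\langle Q_{12}R_{34}\rangle=\frac{a+2b}3.
$$
Consequently
$$
\begin{aligned}
0&\le\frac1{N^2}\sum_{i,j}\mathbb E\big(\langle f'(Y_i)\theta_j\rangle-\langle f'(Y_i)\rangle\langle\theta_j\rangle\big)^2\\
&=\mathbb E\langle Q_{12}(R_{12}-2R_{13}+R_{34})\rangle=\frac{a-b}3+O(N^{-1/4}/\varepsilon).
\end{aligned}
$$
Since $\langle Q_{12}\rangle\ge0$, (8) and (9) give
$$
\partial_t\varphi(t,\beta)=-\tfrac12(a-b)-\tfrac12\big(\mathbb E\langle R_{12}\rangle-q\big)\mathbb E\langle Q_{12}\rangle\le CN^{-1/4}/\varepsilon .
$$
The function $\Psi$ is Lipschitz. Where it is differentiable, its derivative is $\partial_t\varphi$ at a maximizer. Thus
$$
\frac1N\mathbb E\log Z_f\le\Psi(1)\le\Psi(0)+o(1)\le A(q)+\alpha V_f(q)+\frac{2\varepsilon}{1-q}+o(1).
$$
Let $\varepsilon\to0$. ∎

**Corollary 3.2.** *For all $q\in[0,1)$ and $\varepsilon>0$, with high probability $|S|\le\exp(N(A(q)-\alpha B(q)+\varepsilon))$. In particular, if $\alpha>\alpha_{\rm KM}(\kappa)$ then $S=\varnothing$ with high probability.*

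*Proof.* Choose $f$ as above, with $f=0$ on $[\kappa,\infty)$ and $f<0$ elsewhere. Then $|S|\le Z_{nf}$ for every $n\ge1$. For fixed $n$, the variance of $N^{-1}\log Z_{nf}$ is $O(1/N)$. By monotone convergence, $V_{nf}(q)\downarrow-B(q)$ as $n\to\infty$. This proves the first claim. If $\alpha>\alpha_{\rm KM}$, we can choose $q$ and $\varepsilon$ so that the bound is less than $1$. ∎

## 4 Two Inequalities for Pairs

Recall $k$ from (3). Neither of the next two propositions involves $\alpha$ or $\kappa$.

### 4.1 Pairs of Spins

Call $(m,\ell)\in[-1,1]^2$ *admissible* if there are two $\pm1$ variables, each of mean $m$, with covariance $\ell(1-m^2)$. This always holds for $\ell\in[0,1]$. With $p=(1+m)/2$ and $\bar p=1-p$, the conditional entropy of one variable given the other is
$$
K(m,\ell)=p\,\mathrm H(\bar p(1-\ell))+\bar p\,\mathrm H(p(1-\ell)).
$$

**Proposition 4.1.**

*(a) If $(m,\ell)$ is admissible and $|m|<1$, then $K(m,\ell)\le K(m,|\ell|)$.*

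*(b) Let $m=\tanh(\sqrt\psi\,G)$ with $\psi>0$, and put $u=1-m^2$. Let $\ell\in[0,1]$ be any random variable on the same space, and put $\lambda=\mathbb E[u\ell]/\mathbb Eu$. Then*
$$
\mathbb E[\mathcal H(m)+K(m,\ell)]\le k(\lambda)\,\mathbb E\mathcal H(m).
$$

*(c) In the setting of (b), $\mathbb E\mathcal H(m)\le\frac{\pi^2}{12}\mathbb Eu$.*

*Proof.* **Step 1. A series for the mutual information.** Let $I=\mathcal H(m)-K(m,\ell)$ and $u=1-m^2$. Both $I$ and $\partial_\ell I$ vanish at $\ell=0$, and
$$
\partial_\ell^2I=\frac{p\bar p}{1-\ell}\Big(\frac1{p+\bar p\ell}+\frac1{\bar p+p\ell}\Big)=\frac{u}{1-\ell^2}\Big(1-m^2\Big(\frac{1-\ell}{1+\ell}\Big)^2\Big)^{-1}.
$$
The last expression is at least as large at $-|\ell|$ as at $|\ell|$. This proves (a).

For $\ell\in[0,1]$, expanding the geometric series gives $I/u=\sum_{j\ge0}m^{2j}I_j(\ell)$, where
$$
I_j(0)=I_j'(0)=0,\qquad I_j''(\ell)=\frac{(1-\ell)^{2j-1}}{(1+\ell)^{2j+1}}.
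$$
In particular,
$$
I_0(\ell)=\log2-\mathcal H(\ell)=\sum_{n\ge1}\frac{\ell^{2n}}{2n(2n-1)}.
$$
For $j\ge1$ the function $I_j''$ is decreasing. Hence $I_j(\ell)\ge w_j\ell^2$, where
$$
w_j=I_j(1)=\int_0^1\frac{t^{2j}}{1+t}\,\mathrm dt .
$$
We have $2w_1=2\log2-1>3/8$, and $2w_j\ge1/(2j+1)\ge(3/8)^j$ for $j\ge2$. Therefore
$$
\frac Iu\ge\Big(I_0(\ell)-\frac{\ell^2}2\Big)+\frac{\ell^2}{2(1-3m^2/8)},\qquad\qquad\frac{\mathcal H(m)}u=\log2+\sum_{j\ge1}w_jm^{2j}. \tag{12}
$$
The identity on the right is the series at $\ell=1$.

**Step 2. Averaging over $m$.** Let $\widehat{\mathbb E}[\,\cdot\,]=\mathbb E[u\,\cdot\,]/\mathbb Eu$, so that $\lambda=\widehat{\mathbb E}\ell$. Under $\widehat{\mathbb E}$, the density of $|m|$ on $[0,1)$ is proportional to $\exp(-\operatorname{artanh}^2(m)/(2\psi))$. This density is decreasing, so it is a mixture of uniform densities on intervals $[0,v]$ with $v\le1$. Putting $\mu=3\widehat{\mathbb E}m^2$, we get
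$$
0\le\mu\le1,\qquad\widehat{\mathbb E}m^{2j}\le\frac\mu{2j+1}\quad(j\ge1),\qquad\widehat{\mathbb E}u^{-1/2}\le\int_0^1\frac{\mathrm dm}{\sqrt{1-m^2}}=\frac\pi2 .
$$
Also
$$
\int_0^1\frac{\mathcal H(m)}{1-m^2}\,\mathrm dm=\int_0^\infty\Big(\log(1+e^{-2h})+\frac{2h}{e^{2h}+1}\Big)\mathrm dh=\frac{\pi^2}{12}.
$$
So by (12), the ratio $\rho=\mathbb E\mathcal H(m)/\mathbb Eu$ satisfies
$$
\log2\le\rho\le\log2+\mu\Big(\frac{\pi^2}{12}-\log2\Big). \tag{13}
$$
This proves (c).

The right side of (13), multiplied by $1-\mu/8$, is increasing on $[0,1]$. Indeed, its derivative is at least $\frac34(\frac{\pi^2}{12}-\log2)-\frac18\log2>0$. Hence $\rho\,(1-\mu/8)\le\frac78\cdot\frac{\pi^2}{12}$.

**Step 3. The case $\lambda\le0.9$.** In the inequality in (12), apply Jensen's inequality to the first term and Cauchy–Schwarz to the second. This gives
$$
\frac{\mathbb EI}{\mathbb E\mathcal H(m)}\ge\frac1\rho\Big(I_0(\lambda)-\frac{\lambda^2}2+\frac{\lambda^2}{2(1-\mu/8)}\Big)\ge\frac{12}{\pi^2}\Big(I_0(\lambda)+\frac{\lambda^2}{14}\Big)=:\sum_{n\ge1}a_n\lambda^{2n}.
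$$
We must show that this is at least $1-(1-\lambda^2)^{2/3}=:\sum_{n\ge1}c_n\lambda^{2n}$. We have $a_2=1/\pi^2<1/9=c_2$. For $n\ge2$,
$$
\frac{a_{n+1}}{a_n}=\frac{n-2n/(2n+1)}{n+1}\le\frac{n-2/3}{n+1}=\frac{c_{n+1}}{c_n}.
$$
So $a_n<c_n$ for all $n\ge2$, and the difference of the two series, divided by $\lambda^2$, is decreasing. It therefore suffices to check $\lambda=0.9$. There the first series is $0.6717\ldots$ and the second is $0.6695\ldots$.

**Step 4. The case $\lambda\ge0.9$.** Put $\chi=(1-\ell)/2$ and $x=\widehat{\mathbb E}\chi=(1-\lambda)/2\le0.05$. The bound $\mathrm H(t)\le t\log(e/t)$ gives
$$
K(m,\ell)\le u\chi\log\frac{e}{\chi\sqrt u}.
$$
The function $(a,b)\mapsto a\log(eb/a)$ is concave. So Jensen's inequality and Step 2 give
$$
\frac{\mathbb EK(m,\ell)}{\mathbb E\mathcal H(m)}\le\frac x{\log2}\log\frac{e\pi}{2x}\le(3.8x)^{2/3}\le(1-\lambda^2)^{2/3}.
$$
For the middle inequality, note that $x^{1/3}\log(e\pi/(2x))$ is increasing on $(0,0.05]$. At $x=0.05$ the left side is below $0.321$ and the right side is above $0.330$. ∎

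### 4.2 Pairs of Constraints

**Proposition 4.2.** *For every $d>0$ there is $C(d)<\infty$ with the following property. For every $\lambda\in[-1,1]$ there is $b=b(d,\lambda)\in[0,C(d)]$ such that*
$$
\mathbb E_\lambda\big[e^{-b(G_1+G_2)}\,\mathbf 1\{G_1,G_2\ge-d\}\big]\le e^{-k(\lambda)D(d)}. \tag{14}
$$

For $\lambda\in[0,1)$ we use the variable $x=(1-\lambda)/2\in(0,\frac12]$ and regard $k$ as a function of $x$. Subscripts $x,z,d$ denote derivatives. The proof uses the following lemma, which is proved in Section 4.4.

**Lemma 4.3.** *Let $\xi\in\mathbb R$, and write $y=y(\xi)$ and $D=D(d(\xi))$.*

*(a) $y^2\le1.13\,D$.*

*(b) For $x\in(0,\frac12)$, the number $\eta=(1-x)k-1$ is positive, and*
$$
\frac{\eta y^2}{1+\eta y}\le\frac{2xk_x}k\,D .
$$

*Proof of Proposition 4.2.* First let $\lambda\in[0,1)$.

**Step 1. A parabolic equation.** Let $L(x,z)=\mathbb P_\lambda(G_1,G_2\ge z)$ and $\Gamma=-\log L$. By a Gaussian shift, minus the logarithm of the left side of (14) equals
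$$
\Gamma(x,z)-\frac{(z+d)^2}{2(1-x)},\qquad\text{where } z=2(1-x)b-d. \tag{15}
$$
As a function of $b$, this is a constant minus the cumulant generating function of a variable taking both signs. So it has strictly negative second derivative and a unique maximizer. By the implicit function theorem, its maximum $\mathcal C(x,d)$ is smooth. We must show that $\mathcal C\ge kD$.

Write $G_1,G_2=\sqrt{1-x}\,G\pm\sqrt x\,G'$, with $G,G'$ independent. Then
$$
L=\mathbb E[1-\Phi(\zeta)],\qquad\zeta=\frac{z+\sqrt x\,|G'|}{\sqrt{1-x}},\qquad2x\zeta_x=\frac\zeta{1-x}-\frac z{\sqrt{1-x}}.
$$
It follows that $2xL_x=-L_{zz}-zL_z$. Equivalently,
$$
2x\Gamma_x=\Gamma_z^2-\Gamma_{zz}-z\Gamma_z .
$$

At the maximizer in (15), put $P=\Gamma_z>0$. Then $z=(1-x)P-d$ and $b=P/2>0$. The envelope theorem gives $\mathcal C_d=-P$ and $\mathcal C_x=\Gamma_x-P^2/2$. Hence
$$
2x\,\mathcal C_x=P\big((1-x)P-z\big)-\Gamma_{zz}=Pd-\Gamma_{zz}.
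$$
Differentiating $P=\Gamma_z(x,(1-x)P-d)$ in $d$ gives $\mathcal C_{dd}=\Gamma_{zz}\,(1+(1-x)\mathcal C_{dd})$. Therefore
$$
2x\,\mathcal C_x=-d\,\mathcal C_d-\frac{\mathcal C_{dd}}{1+(1-x)\mathcal C_{dd}}. \tag{16}
$$

**Step 2. The maximum principle.** Fix $\varepsilon,x_0\in(0,\frac12)$ and put $\tilde k=(1-\varepsilon)k$. Consider $W=\mathcal C-\tilde kD$ on $[x_0,\frac12]\times(0,\infty)$. Its boundary behavior is as follows.

- At $x=\frac12$ the two Gaussians are independent. So $\mathcal C=2D$ and $W>0$.
- Taking $b=0$ shows that $\mathcal C\ge0$. So $W\ge-2D$, and this bound tends to $0$ as $d\to\infty$.
- The density of $(G_1,G_2)$ is bounded uniformly for $x\in[x_0,\frac12]$. Taking $b=1/d$ gives $\mathcal C\ge2\log(1/d)-O(1)$. Since $\tilde k\le2-2\varepsilon$ and $D\le\log(1/d)+O(1)$ for $d\le1$, we get $W\to\infty$ uniformly as $d\to0$.

Suppose that $W$ takes a negative value. Then it attains its minimum at a point with $x<\frac12$. At that point,
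$$
\mathcal C_x\ge\tilde k_xD,\qquad\mathcal C_d=\tilde kD',\qquad\mathcal C_{dd}\ge\tilde kD''>0 .
$$
Put $\tilde\eta=(1-x)\tilde k-1\in(-1,\eta)$. By (16) and (5),
$$
2x\tilde k_xD\le\tilde ky-\frac{\tilde ky}{1+\tilde\eta y}=\tilde k\,\frac{\tilde\eta y^2}{1+\tilde\eta y}<\tilde k\,\frac{\eta y^2}{1+\eta y}.
$$
Since $\tilde k_x/\tilde k=k_x/k$, this contradicts Lemma 4.3(b). So $W\ge0$. Letting $\varepsilon,x_0\to0$ proves (14) for $\lambda\in[0,1)$.

**Step 3. The remaining claims.** At $\lambda=1$, (4) shows that (14) holds with equality for $b=\mathcal E(\xi)/2$.

Let $f(t)=e^{-bt}\mathbf 1\{t\ge-d\}$, so that the left side of (14) is $\sum_n\hat f_n^2\lambda^n$. This sum is no larger at $-|\lambda|$ than at $|\lambda|$. So for $\lambda<0$ we may take $b(d,\lambda)=b(d,|\lambda|)$.

Finally, for $\lambda\ge0$ the sum is at least $(\mathbb Ef(G))^2$. So (14) implies $1\ge\mathbb Ef(G)\ge e^{bd/2}\,\mathbb P(-d\le G\le-d/2)$, which bounds $b$ in terms of $d$. ∎

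### 4.3 Stability and Uniqueness of the Saddle Point

**Lemma 4.4.** *If $(q,\psi)$ solves (2) and $\alpha\le\alpha_{\rm KM}(\kappa)$, then $\alpha\,\mathbb E\,y(\xi_q)^2\le0.93\,(1-q)$.*

*Proof.* Since $\alpha\le\alpha_{\rm KM}$, the quantity in (6) is nonnegative. Lemma 4.3(a) and Proposition 4.1(c) give
$$
\alpha\,\mathbb Ey(\xi_q)^2\le1.13\,\alpha\,\mathbb ED(d(\xi_q))\le1.13\,\mathbb E\mathcal H(m)\le1.13\cdot\frac{\pi^2}{12}(1-q)\le0.93\,(1-q).\qquad∎
$$

*Proof of Theorem 1.3.* By Lemma 2.2, only uniqueness remains. It suffices to show that $(A-\alpha B)''>0$ at every critical point.

Use (7) with $f=\mathcal E^2$, together with the identity $\mathcal E''=y(2\mathcal E-\xi)-\mathcal E$. By Lemma 4.4, (2) and $y\le1$,
$$
2\alpha B''(q)=\frac{\alpha\,\mathbb E[(y^2+2y\mathcal E^2)(\xi_q)]}{(1-q)^2}\le\frac{0.93+2\psi}{1-q}.
$$

Let $h=\sqrt\psi\,G$, and let $\widehat{\mathbb E}$ be weighted by $\operatorname{sech}^2h$ as before. Integration by parts gives
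$$
1=\widehat{\mathbb E}\Big[\frac{h^2}\psi+2h\tanh h\Big]\le(1+2\psi)\frac{\widehat{\mathbb E}h^2}\psi.
$$
Differentiating the Gaussian density in $1-q=\mathbb E\operatorname{sech}^2h$ then gives
$$
0<\frac{\mathrm dq}{\mathrm d\psi}=\frac{1-q}{2\psi}\Big(1-\frac{\widehat{\mathbb E}h^2}\psi\Big)\le\frac{1-q}{1+2\psi}.
$$
Thus $2A''(q)=\psi'(q)\ge(1+2\psi)/(1-q)>2\alpha B''(q)$. ∎

### 4.4 Auxiliary Lemmas

**Lemma 4.5.** *We have $y^2\le1.13\,D$ for all $\xi$, and $y^2\le1.05\,D$ for $\xi\le-1$. Also $y\ge0.37$ for $\xi\ge-1$.*

*Proof.* Regard everything as a function of $y\in(0,1)$. By (5),
$$
r:=-\frac{\mathrm dy}{\mathrm d\log d}=\frac{d^2y}{1-y}-y,\qquad\qquad\frac{\mathrm dD}{\mathrm dy}=\frac yr .
$$
We have $r>0$ and $\int r\,\mathrm d\log d=1$. So $\liminf_{y\to1}r=0$. Logarithmic differentiation of $r+y=d^2y/(1-y)$ gives
$$
\frac{\mathrm dr}{\mathrm dy}=\frac ry+\frac{r+1}{1-y}-3-\frac{2y}r. \tag{17}
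$$
For each fixed $r>0$, the right side is strictly convex in $y$.

We claim that every superlevel set $\{r>c\}$ with $c>0$ is an interval. Otherwise, since $\liminf_{y\to1}r=0$, some positive level would be crossed downward, then upward, then downward. The right side of (17) would be $\le0$, $\ge0$ and $\le0$ at three successive points with the same value of $r$. This contradicts strict convexity.

We now use the following values, rounded as shown.

| $\xi$ | $\phi(\xi)$ | $1-\Phi(\xi)$ | $\mathcal E$ | $y$ | $r$ | $D$ | $y^2/D$ |
|---|---|---|---|---|---|---|---|
| $-1$ | 0.241971 | 0.841345 | 0.2876 | 0.3703 | 0.6047 | 0.1314 | 1.044 |
| $-1/2$ | 0.352065 | 0.691462 | 0.5092 | 0.5138 | 0.5625 | 0.2393 | 1.103 |

The last assertion of the lemma follows because $y$ is increasing.

Let $f_c=2cD-y^2$. Then $f_c\to0$ as $y\to0$, and $f_c'=2y(c/r-1)$. So $f_c$ decreases on the interval $\{r>c\}$ and is nondecreasing on either side of it.

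Take $c=0.525$. The point $\xi=-1$ lies in $\{r>c\}$, and $f_c$ is positive there. Hence $f_c\ge0$ for $\xi\le-1$.

Next let $c$ be the value of $r$ at $\xi=-1/2$, so that $1.12<2c<1.13$. By the claim and the table, $r\ge c$ for $\xi\in[-1,-\frac12]$ and $r\le c$ for $\xi\ge-\frac12$. So $f_c$ is first nondecreasing, then nonincreasing until $\xi=-\frac12$, and then nondecreasing. It is positive at $\xi=-\frac12$, so it is nonnegative everywhere. ∎

*Proof of Lemma 4.3.* Part (a) is contained in Lemma 4.5. For (b), put $\tau=(1-\lambda^2)^{1/3}$, so that $k=1+\tau^2$. Then
$$
2xk_x=\frac{8\lambda(1-\lambda)}{3\tau},\qquad\eta=\frac{1-\lambda}{2\tau}\big((1+\lambda)^2-\tau\big)>0 .
$$
We must show that $y^2\le c_\lambda(1+\eta y)D$, where
$$
c_\lambda=\frac{2xk_x}{k\eta}=\frac{16\lambda}{3(1+\tau^2)((1+\lambda)^2-\tau)}.
$$
Since $\tau^3=1-\lambda^2$ and $\tau(1-\tau)\ge\tau^2\lambda^2/3$,
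$$
(1+\tau^2)\big((1+\lambda)^2-\tau\big)=2\lambda(1+\lambda)+\lambda(2+\lambda)\tau^2-\tau(1-\tau)\le\lambda T,
$$
where $T=2+2\lambda+(2+\frac23\lambda)\tau^2$. Thus $c_\lambda\ge16/(3T)$.

From $\tau^2\le1-\frac23\lambda^2$ we get
$$
T\le4+\tfrac83\lambda-\tfrac43\lambda^2-\tfrac49\lambda^3\le5.07,
$$
because the cubic is maximized on $[0,1]$ at $\lambda=\sqrt3-1$. So $c_\lambda\ge1.05$ for all $\lambda$. By Lemma 4.5, this settles $\xi\le-1$.

For $\xi\ge-1$ it suffices to show that $c_\lambda(1+0.37\eta)\ge1.13$. There are three cases.

1. If $\lambda\le\frac14$, then $T\le4+\frac83\lambda\le4.7$. So $c_\lambda\ge1.13$.
2. If $\lambda\ge0.9$, then $T\le2+2\lambda+\frac83\tau^2$. This bound is decreasing on $[0.9,1]$ and is less than $4.7$ at $\lambda=0.9$. Again $c_\lambda\ge1.13$.
3. Let $\frac14\le\lambda\le0.9$. The function $1+\eta=\frac12(1+\lambda)k$ is log-concave in $\lambda$ and exceeds $1.22$ at both endpoints. So $\eta\ge0.22$, and $1.05\,(1+0.37\cdot0.22)>1.13$. ∎

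## 5 Satisfiability Lower Bound

We first find many approximate solutions with probability $e^{-o(N)}$. We then pass to exact solutions and to high probability.

**Proposition 5.1.** *Let $0<\alpha<\alpha_{\rm KM}(\kappa)$ and $\varepsilon>0$. For large $N$, with probability at least $e^{-\varepsilon N}$, there are at least $e^{N(\mathrm{RS}(\alpha,\kappa)-\varepsilon)}$ vectors $\theta\in\{\pm1\}^N$ with*
$$
\big\|(\kappa\mathbf 1-X\theta/\sqrt N)_+\big\|_2^2\le\varepsilon N .
$$

The proof occupies Sections 5.1 and 5.2. Let $(q,\psi)$ solve (2) and put $s=\mathrm{RS}(\alpha,\kappa)>0$. Fix a small $\varepsilon>0$. Constants $C$ depend only on $\alpha$ and $\kappa$, while $O(\cdot)$ and $o(\cdot)$ may also depend on $\varepsilon$.

### 5.1 Stage 1: Message Passing

Put $\xi(g)=(\kappa-g)/\sqrt{1-q}$ and $F(g)=\mathcal E(\xi(g))/\sqrt{1-q}$. Then
$$
F'(g)=-\frac{y(\xi(g))}{1-q},\qquad g+(1-q)F(g)=\kappa+\sqrt{1-q}\;d(\xi(g)). \tag{18}
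$$
Starting from $m^0=\sqrt q\,\mathbf 1$ and $n^{-1}=0$, iterate
$$
\begin{aligned}
g^t&=N^{-1/2}Xm^t-(1-q)\,n^{t-1},&n^t&=F(g^t),\\
h^{t+1}&=N^{-1/2}X^{\mathsf T}n^t-\alpha\,\mathbb E[F'(\sqrt qG)]\,m^t,\qquad&m^{t+1}&=\tanh(h^{t+1}).
\end{aligned}
$$
Both nonlinearities are Lipschitz. We use two standard facts, valid for each fixed $t\ge1$.

**State evolution** [BM11, BMN20]. The empirical laws of the rows of $(g^0,\dots,g^t)$ and of $(h^1,\dots,h^t)$ converge in probability, in Wasserstein-2 distance. The limits are centered Gaussian vectors $(\mathsf g^a)$ and $(\mathsf h^a)$. With $\mathsf m^0=\sqrt q$ and $\mathsf m^a=\tanh\mathsf h^a$, their covariances are
$$
\mathbb E\,\mathsf g^a\mathsf g^b=\mathbb E\,\mathsf m^a\mathsf m^b,\qquad\mathbb E\,\mathsf h^{a+1}\mathsf h^{b+1}=\alpha\,\mathbb EF(\mathsf g^a)F(\mathsf g^b).
$$

**Gaussian conditioning** [BM11, Bol14]. Let $\mathcal F$ be generated by $g^0,h^1,\dots,h^t,g^t$. Let $V_0=\operatorname{span}(m^0,\dots,m^t)$ and $U_0=\operatorname{span}(n^0,\dots,n^{t-1})$. The iteration observes $X$ only through its action on $V_0$ and the action of $X^{\mathsf T}$ on $U_0$. So, on an enlarged probability space, there is a standard Gaussian matrix $\widetilde X$ independent of $\mathcal F$ with
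$$
P_{U_0}^\perp\,(X-\widetilde X)\,P_{V_0}^\perp=0. \tag{19}
$$

By (2), every $\mathsf g^a$ has variance $q$ and every $\mathsf h^a$ has variance $\psi$. If $Y,Y'$ are jointly Gaussian with the same law, Mehler's formula and $1-\lambda^n\le n(1-\lambda)$ give
$$
\mathbb E(f(Y)-f(Y'))^2\le\mathbb E[f'(Y)^2]\;\mathbb E(Y-Y')^2 .
$$
We have $\mathbb E\tanh'(\sqrt\psi G)^2\le1-q$. By Lemma 4.4, we also have $\alpha\,\mathbb EF'(\sqrt qG)^2\le0.93/(1-q)$. Therefore
$$
\mathbb E(\mathsf g^{t+1}-\mathsf g^t)^2\le0.93\;\mathbb E(\mathsf g^t-\mathsf g^{t-1})^2 .
$$
Fix $t$ so large that $\alpha\,\mathbb E(\mathsf g^t-\mathsf g^{t-1})^2<\varepsilon^2$. Since $(1-q)F$ is $1$-Lipschitz, (18) shows that with high probability
$$
\big\|N^{-1/2}Xm^t-\kappa\mathbf 1-\sqrt{1-q}\;d(\xi(g^t))\big\|_2\le\varepsilon\sqrt N. \tag{20}
$$

### 5.2 Stage 2: The Conditional Second Moment

**Step 1. Rounding.** Let $[\,\cdot\,]$ denote rounding to the nearest point of a finite grid. Put
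$$
\bar m=\tanh[h^t]\in(-1,1)^N,\qquad\bar d=d(\xi([g^t]))\in(0,\infty)^M .
$$
Let $\bar{\mathsf m},\bar{\mathsf d}$ be the same functions of $\mathsf h^t,\mathsf g^t$. Choose the grid long and fine enough that the following hold.

1. $\mathbb E(\bar{\mathsf m}-\mathsf m^t)^2<\varepsilon^2$ and $\alpha\,\mathbb E(\bar{\mathsf d}-d(\xi(\mathsf g^t)))^2<\varepsilon^2$.
2. The numbers $\mathsf H=\mathbb E\mathcal H(\bar{\mathsf m})$ and $\mathsf D=\alpha\,\mathbb ED(\bar{\mathsf d})$ satisfy $\mathsf H-\mathsf D\ge s-\varepsilon>0$.
3. For every random variable $\ell$ such that $(\bar{\mathsf m},\ell)$ is admissible,
$$
\mathbb E[\mathcal H(\bar{\mathsf m})+K(\bar{\mathsf m},\ell)]\le k(\bar\lambda)\,\mathsf H+\varepsilon,\qquad\bar\lambda=\frac{\mathbb E[(1-\bar{\mathsf m}^2)\ell]}{\mathbb E[1-\bar{\mathsf m}^2]}. \tag{21}
$$

The first two properties follow from dominated convergence and (6). For the third, Proposition 4.1(a) lets us replace $\ell$ by $|\ell|$, since $k$ decreases in $|\lambda|$. We then use Proposition 4.1(b) for $\mathsf m^t$. The error is uniform in $\ell$, because $K$ is uniformly continuous on $[-1,1]\times[0,1]$ and $k$ is uniformly continuous.

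The values of $[h^t]$ partition $[N]$ into a bounded number of *column cells*. The values of $[g^t]$ partition $[M]$ into *row cells*. Define:

- $V\subset\mathbb R^N$, the span of $V_0$, $X^{\mathsf T}U_0$ and the indicators of the column cells;
- $U\subset\mathbb R^M$, the span of $U_0$ and the indicators of the row cells.

Both spaces are $\mathcal F$-measurable and have bounded dimension.

By state evolution, there is an event $\Omega\in\mathcal F$ of probability $1-o(1)$ with three properties. On $\Omega$, the bound (20) holds, the cell proportions are within $o(1)$ of their positive limits, and
$$
\|\bar m-m^t\|_2\le\varepsilon\sqrt N,\qquad\|\bar d-d(\xi(g^t))\|_2\le\varepsilon\sqrt N. \tag{22}
$$
In Steps 2 and 3 we condition on $\mathcal F$ and work on $\Omega$.

**Step 2. First moment.** Let
$$
\Sigma=\big\{\theta\in\{\pm1\}^N:\|P_V(\theta-\bar m)\|_2\le N^{1/4}\big\},\qquad\nu(\theta)=\frac{\widetilde X(\theta-\bar m)}{\|\theta-\bar m\|_2}.
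$$
Each $\nu(\theta)$ is a standard Gaussian vector in $\mathbb R^M$. Call $\theta\in\Sigma$ *good* if
$$
\nu(\theta)\ge-\bar d\qquad\text{and}\qquad\|P_U\nu(\theta)\|_2\le N^{1/4}.
$$
Let $Z$ be the number of good vectors.

Under the product measure on $\{\pm1\}^N$ with mean $\bar m$, we have $\mathbb E\|P_V(\theta-\bar m)\|_2^2\le\dim V$. So $\Sigma$ has mass $1-o(1)$. A point $\theta$ has mass
$$
\exp\Big(-\sum_j\mathcal H(\bar m_j)+[h^t]\cdot(\theta-\bar m)\Big).
$$
On $\Sigma$ the inner product is $O(N^{3/4})$, because $[h^t]\in V$. Hence $|\Sigma|=e^{N\mathsf H+o(N)}$.

Similarly, the event $\|P_U\nu\|_2\le N^{1/4}$ has probability $1-o(1)$ under $\bigotimes_i\pi_{\bar d_i}$. By (4), on this event and on $\{\nu\ge-\bar d\}$, the density of $\bigotimes_i\pi_{\bar d_i}$ with respect to the Gaussian law is $e^{N\mathsf D+o(N)}$. So each $\theta\in\Sigma$ is good with probability $e^{-N\mathsf D+o(N)}$, and
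$$
\mathbb E[Z\mid\mathcal F]=e^{N(\mathsf H-\mathsf D)+o(N)} .
$$

**Step 3. Second moment.** Classify the pairs $(\theta,\theta')\in\Sigma^2$ by their joint empirical law on each column cell. There are $N^{O(1)}$ classes. The class determines the cosine $\lambda$ of the angle between $\theta-\bar m$ and $\theta'-\bar m$.

On each cell, both empirical means are $\bar m+o(1)$. So the joint empirical law is within $o(1)$ of the law with some admissible parameters $(\bar m,\ell)$. These values define $\ell$ as a function of $[\mathsf h^t]$, and $\lambda=\bar\lambda+o(1)$ in the notation of (21). By the entropy bound for multinomial coefficients and (21), the number of pairs in the class is at most
$$
\exp\big(Nk(\lambda)\mathsf H+\varepsilon N+o(N)\big).
$$

For a pair in this class, the vectors $(\nu_i(\theta),\nu_i(\theta'))$, $i\in[M]$, are independent Gaussian pairs of correlation $\lambda$. Let $b_i=b(\bar d_i,\lambda)$ be given by Proposition 4.2. The vector $b$ lies in $U$, and its entries are bounded uniformly in $\lambda$. If both vectors are good, then $b\cdot(\nu(\theta)+\nu(\theta'))=O(N^{3/4})$. So both are good with probability at most
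$$
e^{O(N^{3/4})}\prod_{i\le M}\mathbb E_\lambda\big[e^{-b_i(G_1+G_2)}\mathbf 1\{G_1,G_2\ge-\bar d_i\}\big]\le e^{-Nk(\lambda)\mathsf D+o(N)}.
$$
All errors are uniform over classes. Since $k\le2$ and $\mathsf H-\mathsf D>0$, summing over classes gives
$$
\mathbb E[Z^2\mid\mathcal F]\le e^{2N(\mathsf H-\mathsf D)+\varepsilon N+o(N)}.
$$
By the Paley–Zygmund inequality, for large $N$,
$$
\mathbb P\big(\Omega\cap\{Z\ge e^{N(s-2\varepsilon)}\}\big)\ge e^{-2\varepsilon N}. \tag{23}
$$

**Step 4. Good vectors are approximate solutions.** Outside an event of probability $e^{-N}$, both $X$ and $\widetilde X$ have operator norm at most $C\sqrt N$. Assume this and the event in (23). Together they have probability at least $e^{-3\varepsilon N}$.

Let $\theta$ be good and put $w=\theta-\bar m$. By (19) and $X^{\mathsf T}U_0\subset V$,
$$
(X-\widetilde X)w=P_{U_0}XP_Vw-\|w\|_2\,P_{U_0}\nu(\theta)+P_{U_0}^\perp(X-\widetilde X)P_{V_0}w .
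$$
Each of the three terms has norm $O(N^{3/4})$.

Since $\bar m\in V$, we have $\|w\|_2^2=N-\|\bar m\|_2^2+o(N)$. So $\sigma=\|w\|_2/\sqrt N$ is within $C\varepsilon$ of $\sqrt{1-q}$. Write $\theta=m^t+(\bar m-m^t)+w$ and use (20) and (22). This gives
$$
\big\|N^{-1/2}X\theta-\kappa\mathbf 1-\sigma\,(\bar d+\nu(\theta))\big\|_2\le C\varepsilon\sqrt N .
$$
The vector $\bar d+\nu(\theta)$ is nonnegative, so $\|(\kappa\mathbf 1-X\theta/\sqrt N)_+\|_2\le C\varepsilon\sqrt N$. As $\varepsilon$ was arbitrary, Proposition 5.1 follows. ∎

### 5.3 Stage 3: Exact Solutions

We use the following estimate of Talagrand [Tal99, Tal11], in the form given in [NS23, Theorem 1.2].

> For every $\kappa$ and every small $\delta>0$ there is $C$ such that the following holds. Let $T\subset\{\pm1\}^N$ with $|T|\ge e^{\delta N}$, and let $C\le w\le N/C$. With probability at least $1-e^{-w/C}$, at least a fraction $e^{-w}$ of the points $\theta\in T$ satisfy $X_1\cdot\theta\ge\kappa\sqrt N$.

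**Lemma 5.2.** *Let $L=\max\{\log|S|,\delta N\}$ for a small fixed $\delta>0$. For every $\varepsilon>0$ there is $c>0$ such that $\mathbb P(|L-\mathbb EL|\ge\varepsilon N)\le e^{-cN}$ for large $N$.*

*Proof.* Let $\Delta_i\in[0,N]$ be the increase in $L$ when constraint $i$ is deleted. It vanishes unless the other constraints have at least $e^{\delta N}$ solutions. In that case it is at most minus the logarithm of the fraction of those solutions that satisfy constraint $i$. Talagrand's estimate and the bound $\Delta_i\le N$ therefore give a constant $C'$ with
$$
\mathbb P\big(\Delta_i>w\mid(X_j)_{j\ne i}\big)\le C'e^{-w/C'}\qquad\text{for all }w\ge0 .
$$
The variable $L+\Delta_i$ does not depend on $X_i$. So the $i$-th increment of the row-exposure martingale of $L$ is
$$
\mathbb E[\Delta_i\mid X_1,\dots,X_{i-1}]-\mathbb E[\Delta_i\mid X_1,\dots,X_i].
$$
By Jensen's inequality, these increments have uniformly bounded conditional exponential moments. Bernstein's inequality for martingales completes the proof. ∎

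*Proof of Theorems 1.1 and 1.2.* Corollary 3.2 gives the upper bound in both theorems. For the lower bounds, fix $0<\alpha<\alpha_{\rm KM}(\kappa)$ and $0<a<\mathrm{RS}(\alpha,\kappa)$. By Lemma 2.2(c), there are $\alpha'>\alpha$ and $\kappa'>\kappa$ with $\mathrm{RS}(\alpha',\kappa')>a$. In particular $\alpha'<\alpha_{\rm KM}(\kappa')$.

Apply Proposition 5.1 at margin $\kappa'$ with $M'=\lfloor\alpha'N\rfloor$ rows. Each vector it provides violates at most
$$
j=\big\lfloor\varepsilon N/(\kappa'-\kappa)^2\big\rfloor
$$
of the constraints at margin $\kappa$. We have $\binom{M'}j\le e^{\varepsilon'N}$, where $\varepsilon'\to0$ as $\varepsilon\to0$. Take $\varepsilon$ small enough that $M'-j\ge M$ for large $N$, and that $\mathrm{RS}(\alpha',\kappa')-\varepsilon-\varepsilon'\ge a$.

By the pigeonhole principle, with probability at least $e^{-\varepsilon N}$, some set of $M'-j$ rows has at least $e^{aN}$ solutions at margin $\kappa$. The rows are exchangeable, so a union bound over these sets gives
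$$
\mathbb P\big(|S_{M,N}|\ge e^{aN}\big)\ge\mathbb P\big(|S_{M'-j,N}|\ge e^{aN}\big)\ge e^{-(\varepsilon+\varepsilon')N}.
$$
Since $\varepsilon$ is arbitrary, the left side is $e^{-o(N)}$.

Now apply Lemma 5.2 with $\delta<a$. Its upper tail bound forces $\mathbb EL\ge(a-o(1))N$. Its lower tail bound then gives $L\ge(a-o(1))N$ with high probability, and on this event $L=\log|S|$. Letting $a\uparrow\mathrm{RS}(\alpha,\kappa)$ proves Theorem 1.2.

In particular, $S\ne\varnothing$ with high probability at every density below $\alpha_{\rm KM}(\kappa)$. The sets $S_{M,N}$ decrease in $M$, so this and Corollary 3.2 prove Theorem 1.1. ∎
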